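# Percolation of hard spheres in every dimension, at every connection distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Join two spheres of a packing when the gap between them is at most ε. We prove that for every dimension d ≥ 2 and every ε > 0, every hard-sphere Gibbs measure of sufficiently large activity almost surely has an infinite cluster. The probability that a ball of radius n meets no infinite cluster is at most C exp(−cn^{d−1}). The same holds for limits of uniformly random periodic packings of nearly maximal density. This proves a conjecture of Bowen, Lyons, Radin and Winkler, and its analogue in all dimensions. The proof uses no information about the structure of densest packings.

## 1. Introduction

A *packing* is a set $\omega\subset\mathbb R^d$ of *particles* at mutual distance at least 1. The *gap* between particles $x,y$ is $|x-y|-1$. A *$g$-path* is a finite sequence of particles with consecutive gaps at most $g$. The corresponding connected components are the *$g$-clusters*. Balls $B(x,r)$ are closed.

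A *Gibbs measure of activity $z$* is a law on packings with the following property for every bounded Borel set $\Lambda$. Given $\omega\setminus\Lambda$, the set $\omega\cap\Lambda$ is a Poisson process of intensity $z$, conditioned on $\omega$ being a packing.

### Previous results

Almost sure existence of an infinite $\varepsilon$-cluster, for all Gibbs measures of large activity, was known in the following cases.

- Aristoff [2] proved it for $d=2$ and $\varepsilon>1/2$, and remarked that his argument extends to $d=3$.
- Stucki's theorem on general Gibbs processes [7] gives it for all $d\ge2$ when $\varepsilon>1$.
- Magazinov [6] proved it for $d=2$ and every $\varepsilon>0$, with an exponential bound for annulus crossings. His proof uses the stability of the hexagonal packing and the intersection of planar circuits. He notes that the stability input has an analogue for $d=3$, and that he knows of none for $d\ge4$.

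The question goes back to Bowen, Lyons, Radin and Winkler [4, §7]. They conjectured percolation in the plane, for every $\varepsilon>0$, for limits of random periodic packings of prescribed high *density*. As pointed out in [6, §1], whose formulation we follow, the theorem for high activity does not by itself settle this conjecture. To my knowledge, the conjecture was open, as was the case of small $\varepsilon$ in every dimension $d\ge3$.

### New results

**Theorem 1.** Let $d\ge2$ and $\varepsilon>0$. There are $z_0,c,C>0$, depending only on $d$ and $\varepsilon$, such that every Gibbs measure $P$ of activity $z\ge z_0$ satisfies
$$P\big(\text{no infinite }\varepsilon\text{-cluster meets }B(0,n)\big)\le Ce^{-cn^{d-1}}\qquad(n\ge1).\tag{1}$$
In particular, an infinite $\varepsilon$-cluster exists almost surely.

In the notation of [2], this replaces $L>3r$ in the plane by the optimal condition $L>2r$ in every dimension.

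Let $\rho_d$ be the maximal number of particles per unit volume in a packing of $\mathbb R^d$. Let $P_{L,N}$ be the uniform law on $N$-particle packings of the torus $\mathbb R^d/L\mathbb Z^d$, viewed as periodic packings. It is defined whenever these packings have positive Lebesgue measure.

**Theorem 2.** Let $d\ge2$ and $\varepsilon>0$. There is $\rho_0<\rho_d$ such that (1) holds for every weak limit $P$ of measures $P_{L,N}$ with $L\to\infty$ and $N/L^d\to\rho>\rho_0$.

For $d=2$ this proves the conjecture of [4]. The thresholds given by the proof are very poor, and we do not track them.

### Idea of the proof

Suppose a large cluster avoids a large ball. It then has many exposed caps, each of which can be pushed outwards by a fixed amount $\eta$ while stretching the cluster's edges only very slightly. An entropy estimate (§3) shows that the cluster then very probably contains a particle that looks as if it had already been pushed.

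We repeat this on a bounded number of scales (§5), each time pushing caps that contain the particles found on the previous scale. In the end, either the cluster spreads in all directions, or some particle has been pushed so far in one direction that a local rearrangement opens a hole for a new sphere. Holes are unlikely at high activity or density.

Moving particles to create room for an insertion is Aristoff's idea [2]. The alternative between a connection and a hole appears in Magazinov's Thin Box Lemma [6]. Our count of cluster mergers is in the spirit of Aizenman, Kesten and Newman [1]. Raising the connection distance in small steps is a form of sprinkling, as in [3, 5].

## 2. Preliminaries

### 2.1 Constants

We may assume $\varepsilon\le1$. Fix $\eta\le\varepsilon/2$ with $1/\eta\in\mathbb N$, and call the $\eta$-clusters *grains*. Put
$$\mu=\eta/100,\qquad \sigma=\eta/10,\qquad \beta=\sigma^2/20,\qquad m_*=4/\eta .$$
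Rational unit vectors are dense in the sphere. Choose a finite set $\mathcal E$ of them such that every unit vector is within $\mu$ of $\mathcal E$. Put
$$K=m_*|\mathcal E|,\quad n_0=(2d+3)K,\quad t=\eta/n_0,\quad \alpha=t^2/4,\quad H=2K+3n_0,\quad \lambda=160H/\alpha^2 .$$
Note that $K\ge8$ and $\alpha\le\mu$.

Choose a finite set $\mathcal F\supset\mathcal E$ of rational unit vectors such that every unit vector is within $\alpha/2$ of $\mathcal F$. Choose $q_0\in\mathbb N$ with $t\mathcal F\subset q_0^{-1}\mathbb Z^d$. Finally, set
$$c_k=\eta+(2d+3)kt\qquad(0\le k\le K),$$
so that $c_K=2\eta\le\varepsilon$. All these quantities depend only on $d$ and $\varepsilon$.

For $u:\omega\to\mathbb R^d$, we write $\omega+u$ for the family $(x+u(x))_{x\in\omega}$. Particles keep their identities when moved.

### 2.2 A finite-volume statement

Let $\Lambda$ be a bounded Borel set. A law $P$ is *uniform in $\Lambda$* if, given $\omega\setminus\Lambda$ and $|\omega\cap\Lambda|$, the randomly ordered particles in $\Lambda$ are Lebesgue-uniform on the tuples that complete $\omega\setminus\Lambda$ to a packing. This property passes to Borel subsets of $\Lambda$. It is preserved by conditioning on events determined outside $\Lambda$.

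We say that $P$ has *$\delta$-rare holes in $\Lambda$* if, for all $j$ and all balls $B(w_i,1+\beta)\subset\Lambda$, $1\le i\le j$, with centres at mutual distance at least 3,
$$P(\text{none of these balls contains a particle})\le\delta^j .$$

**Theorem 3.** There are $\delta,c,C>0$, depending only on $d$ and $\varepsilon$, with the following property. Let $C\le n\le n'$. Suppose $P$ is uniform in $B(0,Cn')$ and has $\delta$-rare holes there. Then, with probability at least $1-Ce^{-cn^{d-1}}$, an $\varepsilon$-path joins $B(0,n)$ to $\{x:|x|\ge n'\}$.

*Proof of Theorems 1 and 2 from Theorem 3.* Let $v_\beta$ be the volume of $B(0,\beta)$. If the $j$ balls above are empty, we may insert one particle anywhere in each $B(w_i,\beta)$. The inserted particles can be recovered from the resulting packing.

A Gibbs measure is uniform in every bounded Borel set. The insertion gives $(zv_\beta)^jP(\text{all }j\text{ balls are empty})\le1$. So Theorem 3 applies when $z\ge1/(\delta v_\beta)$. Letting $n'\to\infty$, and enlarging $C$ to cover small $n$, gives (1).

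On the torus, let $Z_i$ be the volume of the set of ordered $i$-particle packings, divided by $i!$. Given such a packing, add particles until no more fit. At most $\rho_dL^d-i$ are added, and the unit balls around them cover every position that was initially available. Hence
$$Z_{i+1}\le\theta Z_i\quad(i\ge N),\qquad\text{where }\theta=\operatorname{vol}B(0,1)\,\frac{\rho_dL^d-N}{N}.$$
For $j$ balls as above in $B(0,L/4)$, with $L$ large, insertion gives
$$v_\beta^jZ_N\,P_{L,N}(\text{all }j\text{ balls are empty})\le Z_{N+j}\le\theta^jZ_N.$$
Thus the packing restricted to $[-L/2,L/2)^d$ is uniform in $B(0,L/4)$ and has $(\theta/v_\beta)$-rare holes there.

If $\rho_0$ is close enough to $\rho_d$, Theorem 3 applies for fixed $n,n'$ and all large $L$. The crossing event is closed in the vague topology, because a crossing can be stopped inside $B(0,n'+2)$. The lower bound therefore passes to weak limits. Now let $n'\to\infty$. ∎

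### 2.3 Two elementary tools

**Lemma 4.** Let $P$ be uniform in a set $B$ that can hold at most $h$ particles. Let $U\subset\mathbb R^d$ be finite and nonempty, and let $G$ be an event. Let $N_G(\omega)$ count the maps $u:\omega\cap B\to U$, extended by zero, for which the moved particles stay in $B$ and $\omega+u$ is a packing in $G$. Then $\mathbb E N_G\le|U|^hP(G)$.

*Proof.* Condition on the exterior and on the number $j\le h$ of particles in $B$. Their density is constant on the admissible subset of $B^j$. Each of the $|U|^j$ possible maps is a translation of $\mathbb R^{dj}$, so it preserves Lebesgue measure. ∎

Call an event *$p$-rare in $\Lambda$* if it is determined by $\omega\cap\Lambda$ and has probability at most $p$ under every law uniform in $\Lambda$. It is then $p$-rare in every larger set. Suppose $j$ events are $p$-rare in disjoint sets, and $P$ is uniform in each of these sets. Successive conditioning shows that their intersection has probability at most $p^j$.

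**Lemma 5.** For every $\Delta\in\mathbb N$ there is $p_\Delta>0$ with the following property. Let $I\subset\mathbb Z^d$ be finite. Suppose that events $(E_i)_{i\in I}$ satisfy $P(\bigcap_{i\in J}E_i)\le p_\Delta^{|J|}$ whenever the sites of $J\subset I$ have mutual $\ell^\infty$-distance at least $\Delta$. Then
$$P(\text{at least half of the }E_i\text{ occur})\le10^{-d|I|}.$$

*Proof.* A set of at least $|I|/2$ sites has at least $|I|/(2\Delta^d)$ sites in one residue class modulo $\Delta$. So the probability is at most $2^{|I|}p_\Delta^{|I|/(2\Delta^d)}$. Take $p_\Delta$ small. ∎

## 3. Many possible pushes force a marked particle

In this section we fix $b\in(0,1]$, $r\ge1$, and a finite set $U\subset B(0,1/2)$ containing $0$. We also fix a measurable rule that declares some particles *marked*. Whether $x$ is marked must depend only on $x$ and $\omega\cap B(x,r)$.

Let $\Lambda$ be a ball with centre $o$ and radius at least 1. The *root* is the particle in $B(o,1/3)$, if there is one. A set of sites of $\mathbb Z^d$ is *separated* if its sites are at distance at least $10r$ from each other, from $o$, and from the complement of $\Lambda$.

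A *push at* $v\in\mathbb Z^d$ is a map $u:\omega\to U$, vanishing outside $B(v,r)$, such that $\omega+su$ is a packing for all $s\in[t,1]$. Overlaps are allowed for $0<s<t$.

A set $I$ of sites is *ready* if there are a connected graph $T$ on some of the particles in $\Lambda$, containing the root, and for each $v\in I$ a push $u_v$ at $v$ and a vertex $x_v$ of $T$ in $B(v,r)$, such that:

- every edge of $T$ has gap at most $b$ in $\omega+su_v$, for all $s\in[0,1]$;
- the particle $x_v$ is marked in $\omega+u_v$.

**Lemma 6.** Let $\ell\ge1$ and $M\ge2\ell$ be integers, and let $P$ be uniform in $\Lambda$. Consider the event that there is a separated ready set of $M$ sites, but no $(b+2\ell t)$-path in $\Lambda$ joins the root to a marked particle. Its probability is at most $CM^{-\ell}$, where $C$ depends only on $d,\ell,t,r,|U|$.

*Proof.* All paths in this proof lie in $\Lambda$. Put $B_v=B(v,3r)$ and $b_j=b+2(\ell-j)t$. Let $W$ bound the number of particles in a union of $\ell$ balls of radius $3r$. A push at $v$ keeps the moved particles in $B_v$, and changes no positions or marks outside $B_v$.

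For $0\le j\le\ell$, let $E_j$ be the event that there is a separated set $I\sqcup J$ such that:

- $I$ is ready, $|I|=M-j$ and $|J|=j$;
- every marked particle joined to the root by a $b_j$-path lies in $\bigcup_{w\in J}B_w$.

The event in the lemma is $E_0$. It suffices to prove
$$(M-j)P(E_j)\le C'P(E_{j+1})\qquad(0\le j<\ell),\tag{2}$$
with $C'$ depending only on $d,\ell,t,r,|U|$.

*Flagged sites.* Let $n(g)$ be the number of marked particles joined to the root by a $g$-path. Let $n(g-)$ be the number joined by a path with all gaps strictly below $g$. Call a site $v$ with $B_v\subset\Lambda$ *flagged* if at least one of the following holds:

1. $n(b)\le W$, and $B_v$ contains a marked particle joined to the root by a $b$-path.
2. Some pair of particles in $\Lambda$, at least one of them in $B_v$, has a gap $g$ with $n(g-)\le W$ and $n(g-)<n(g)$.

The first condition involves at most $W$ particles. Since $n$ is nondecreasing and integer-valued, the second involves at most $W+1$ values of $g$. Almost surely, distinct pairs in $\Lambda$ have distinct gaps. So the number of flagged sites is almost surely bounded by a constant $C''(d,\ell,r)$.

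Let $G_v$ be the event that $E_{j+1}$ holds and $v$ is flagged. Then
$$\sum_vP(G_v)\le C''P(E_{j+1}).\tag{3}$$

*Claim.* Let $\omega\in E_j$, with sets $I,J$ as above. Let $v\in I$ and $\omega_s=\omega+su_v$. Then either $\omega_1\in G_v$, or $\omega_s\in G_v$ for a set of $s\in[t,1]$ of measure at least $t$.

By separation, $I\setminus\{v\}$ is ready in $\omega_s$ for every $s\in[t,1]$, with the same graph and pushes. Indeed, an edge of $T$ has length at most 2, so at most one of the pushes affects it.

Let $\mathcal M$ be the set of marked particles in $\Lambda$ outside $\bigcup_{w\in J\cup\{v\}}B_w$. This set does not depend on $s$. Let $F(s)$ be the minimum, over all paths in $\omega_s$ from the root to $\mathcal M$, of the largest gap on the path. Put $F=\infty$ if $\mathcal M$ is empty. Then $F(0)>b_j$. Moreover, $\omega_s\in E_{j+1}$ whenever $s\ge t$ and $F(s)>b_{j+1}$.

If $F(1)>b_{j+1}$, then $n(b)\le W$ in $\omega_1$. The particle $x_v$ is marked and is joined to the root through $T$. So condition 1 holds, and $\omega_1\in G_v$.

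Suppose instead that $F(1)\le b_{j+1}$. The function $F$ is 1-Lipschitz, so $F(t)>b_j-t=b_{j+1}+t$. Pairs of unmoved particles have only finitely many gaps. Consider the times $s\in[t,1]$ at which $F(s)$ lies in $(b_{j+1},b_{j+1}+t)$ and is none of these gaps. By the Lipschitz property, these times have measure at least $t$.

At such a time, $g=F(s)$ is the gap of a pair containing a moved particle. Paths from the root with all gaps below $g$ do not reach $\mathcal M$, so $n(g-)\le W$. Some $g$-path reaches $\mathcal M$, so $n(g)>n(g-)$. Condition 2 holds, and the claim follows.

Let $N_{v,s}$ be the count from Lemma 4 for the set $B_v$, the vectors $sU$ and the event $G_v$. The claim gives
$$(M-j)\mathbf 1_{E_j}\le\sum_v\Big(N_{v,1}+\frac1t\int_t^1N_{v,s}\,ds\Big).$$
Taking expectations, Lemma 4 and (3) give (2) with $C'=C''|U|^W/t$. ∎

## 4. The lead of a particle

We now define how far a particle appears to have been pushed. For $e\in\mathcal E$, let
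$$\Gamma_e=\{u:\big|u-|u|e\big|\le\mu|u|\},\qquad \Pi_e=\{v:v\cdot e\ge2\mu|v|\}.$$
The first set is a narrow convex cone around $e$. The second is a cone slightly smaller than a half-space.

Let $x\in\omega$, let $q$ be a positive multiple of $q_0$, and let $1\le m\le K$. An *$(e,q)$-certificate of order $m$ for $x$* is a map $u:\omega\to\Gamma_e\cap q^{-1}\mathbb Z^d$, vanishing outside $B(x,q)$, with the following properties. We write $y^\circ=y-u(y)$.

- **(L1)** $\omega-u$ is a packing, $|u|\le m\eta$ everywhere, and $u(x)\cdot e\ge m\eta/2$.
- **(L2)** If $y^\circ-x^\circ\in\Pi_e$, then either $u(y)\cdot e\ge\eta/2$, or else $u(y)=0$ and $|y^\circ-x^\circ|>1+\eta$.

Let $\operatorname{lead}_{e,q}(x)$ be the largest order of such a certificate, or $0$ if there is none. Since $|u|\le K/2$, the lead is determined by $\omega\cap B(x,q+K)$. It does not decrease when $q$ is replaced by a multiple of $q$.

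**Lemma 7 (a large lead gives a hole).** Suppose $\operatorname{lead}_{e,q}(x)\ge m_*$. By moving particles of $B(x,q)$ by vectors in $q^{-1}\mathbb Z^d\cap B(0,K)$, one can obtain a packing with an empty ball of radius $1+2\beta$ centred in $B(x,K)$.

*Proof.* Take a certificate $u$ of order at least $m_*$, so that $|u(x)|\ge2$. Call $y$ *forward* if $y^\circ-x^\circ\in\Pi_e$. In particular, $x$ is forward. Leave the forward particles in place, and move every other particle $y$ to $y^\circ$.

To see that this gives a packing, we need only check a forward particle $y$ with $u(y)\ne0$ against a non-forward particle $y_1$. Put $w=y^\circ-y_1^\circ$ and $a=|u(y)|\ge\eta/2$. By the triangle inequality, $w\cdot e\ge-2\mu|w|$. Hence $w\cdot u(y)\ge-3\mu a|w|$, and
$$|w+u(y)|^2\ge|w|^2+a(a-6\mu|w|).$$
If $|w|\le2$, this is at least $|w|^2\ge1$, since $a\ge12\mu$. If $|w|>2$, it is at least $(1-9\mu^2)|w|^2\ge1$.

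We next show that every particle of the new packing has squared distance at least $1+\sigma^2/2$ from $x^\circ+\sigma e$. This suffices, because $1+\sigma^2/2>(1+2\beta)^2$. Write $v=y^\circ-x^\circ$, so that $|v|\ge1$ unless $y=x$.

- If $y$ is not forward, then $|v-\sigma e|^2\ge|v|^2-4\mu\sigma|v|+\sigma^2\ge1+\sigma^2/2$, since $\sigma=10\mu$.
- If $y$ is forward and $u(y)=0$, its distance from that point exceeds $1+\eta-\sigma=1+9\sigma$.
- If $y$ is forward and $a=|u(y)|\ge\eta/2=5\sigma$, then
$$v\cdot(u(y)-\sigma e)\ge(a-\sigma)\,2\mu|v|-\mu a|v|\ge0.$$
The squared distance is therefore at least $|v|^2+(a-\sigma)^2$. This is at least $1+16\sigma^2$ if $y\ne x$, and at least $(2-\sigma)^2$ if $y=x$. ∎

**Lemma 8 (small grains give a large lead).** Suppose all grains meeting $B(x,m_*(S+6))$ have diameter less than $S$. Then $\operatorname{lead}_{e,q}(x)\ge m_*$ for every $e\in\mathcal E$ and every multiple $q\ge m_*(S+6)$ of $q_0$.

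*Proof.* Let $X_1$ be the grain of $x$. Let $X_{i+1}$ be the union of the grains within distance 6 of $X_i$. Then $X_i\subset B(x,i(S+6))$ for $i\le m_*$. Put
$$u(y)=\eta\,\#\{i\le m_*:y\in X_i\}\,e.$$
This map is constant on grains. Its values differ by at most $\eta$ on pairs within distance 6, and by at most 4 on all pairs. Hence $\omega-u$ is a packing, and (L1) holds with $u(x)=4e$. If $u(y)=0$, then $|y-x|>6$, so $|y^\circ-x^\circ|>2$. This gives (L2). ∎

**Lemma 9 (pushing a cap).** Let $D\ge1$, $R=\lambda D$ and $r=20HD/\alpha$. Let $a,\zeta\in\mathbb R^d$ with $|a-\zeta|=R$. Suppose $X\subset\omega$ satisfies:

- every particle of $X$ is at distance at least $R-2D$ from $\zeta$;
- every particle with gap at most $\eta$ to a particle of $X\cap B(a,R)$ belongs to $X$.

Choose $f\in\mathcal F$ within $\alpha/2$ of $\nu=(\zeta-a)/R$, and $e\in\mathcal E$ within $\mu$ of $f$. Then for every $x\in X\cap B(a,D)$ there is a map $u:\omega\to\{jtf:0\le j\le n_0\}$, vanishing outside $B(x,r)$, such that:

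(a) $\omega+su$ is a packing for all $s\in[t,1]$.

(b) $|u(y)-u(y')|\le t$ whenever $y,y'\in X$ and $|y-y'|\le2$.

(c) If $\operatorname{lead}_{e,q}(x)=m<K$ in $\omega$, then $\operatorname{lead}_{e,q'}(x)\ge m+1$ in $\omega+u$, for every multiple $q'\ge q+r+1$ of $q$.

*Proof.* Define
$$\psi(y)=(y-x)\cdot f-\alpha|y-x|,\qquad \varphi(y)=t\,\#\{1\le j\le n_0:\psi(y)\ge-2K-3j\}.$$
Then $\varphi=\eta$ where $\psi\ge-2K$, and $\varphi=0$ where $\psi<-H$. The function $\psi$ is $(1+\alpha)$-Lipschitz. So the values of $\varphi$ at points within distance 2 differ by $0$ or $t$. Set $u=\varphi f$ on $X\cap B(x,r)$, and $u=0$ elsewhere.

For $y\in X$, expanding $|y-\zeta|^2\ge(R-2D)^2$ gives
$$(y-a)\cdot\nu\le\frac{|y-a|^2}{2R}+2D.$$
Suppose also that $r\le|y-x|\le r+2$, so that $|y-a|\le2r$. Since $R=8r/\alpha$, we obtain
$$\psi(y)\le\frac{2r^2}{R}+3D-\frac{\alpha r}{2}=3D-5HD<-H.$$
Consequently, $u=\varphi f$ on all of $X\cap B(x,r+2)$. This proves (b).

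For (a), all relative displacements are at most $\eta$. So we need only consider a pair $y,y'$ with gap at most $\eta$ and $u(y)\ne u(y')$. Both particles then lie in $X\cap B(x,r+2)$, and we may assume $\varphi(y)=\varphi(y')+t$. Then $\psi(y)>\psi(y')$, which implies $(y-y')\cdot f\ge-\alpha|y-y'|\ge-2\alpha$. For $s\ge t$ we have $st\ge4\alpha$, and therefore
$$|y-y'+stf|^2\ge|y-y'|^2+st(st-4\alpha)\ge1 .$$

For (c), let $\bar u$ be a certificate of order $m$, or let $\bar u=0$ if $m=0$. We check that $\bar u+u$ is an $(e,q')$-certificate of order $m+1$ in $\omega+u$. The positions $y^\circ$ are unchanged. The conditions on values and support hold by the convexity of $\Gamma_e$ and the choice of $q'$. Condition (L1) holds because $|u|\le\eta$ and $u(x)=\eta f$.

For (L2), suppose $v=y^\circ-x^\circ\in\Pi_e$. Then $v\cdot f\ge\mu|v|\ge\alpha|v|$, so $\psi(x+v)\ge0$. Since $|y-(x+v)|=|\bar u(y)-\bar u(x)|\le K$, we get $\psi(y)\ge-2K$. Hence $\varphi(y)=\eta$, and there are three cases.

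- If $u(y)=\eta f$, the first alternative of (L2) holds.
- If $u(y)=0$ and $m\ge1$, the alternative that held for $\bar u$ still holds.
- If $u(y)=0$ and $m=0$, then $y\notin X\cap B(x,r)$. So $|y-x|>1+\eta$, and the second alternative holds. ∎

## 5. Induction over scales

We define scales for $0\le k\le K$, starting with $S_0=q_0+K$. Given $S_k$ and $q_k$, put
$$D_k=50S_k,\qquad R_k=\lambda D_k,\qquad r_k=20HD_k/\alpha .$$
Let $q_{k+1}$ be a multiple of $q_k$ with $q_{k+1}\ge q_k+r_k+1$. Only then do we choose
$$S_{k+1}\ge q_{k+1}+K+10R_k,$$
as large as Proposition 10 requires.

Two particles are *$k$-linked* if a $c_k$-path of diameter at most $D_k$ joins them. Let $C_k(a)$ be the set of particles $k$-linked to $a$, including $a$ itself.

Define sets $V_k\subset\omega$ recursively, starting with $V_0=\omega$. A *$k$-component* is a connected component of the graph on $V_k$ whose edges are the $k$-linked pairs. The linking paths may use any particles of $\omega$. Let $V_{k+1}$ be the union of the $k$-components of diameter at least $S_{k+1}$.

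Induction on $k$ gives two facts.

- **(F1)** Every grain of diameter at least $S_k$ is contained in $V_k$.
- **(F2)** Whether $a\in V_k$ is determined by $\omega\cap B(a,2S_k)$.

For (F2), it suffices to explore the $k$-component of $a$ until it leaves $B(a,S_{k+1})$. This uses only the particles in $B(a,S_{k+1}+2D_k)$.

Call $a\in V_k$ *$k$-spreading* if
$$C_k(a)\cap V_k\cap B(v,S_k)\ne\emptyset\qquad\text{for every }v\in B(a,2S_k).$$
Put
$$\Phi_k(a)=\sum_{e\in\mathcal E}\ \max_{x\in C_k(a)}\operatorname{lead}_{e,q_k}(x).$$
Call $a$ *$k$-bad* if $a\in V_k$, $a$ is not $k$-spreading, and $\Phi_k(a)<k$. This property is determined by $\omega\cap B(a,D_k+2S_k)$.

**Proposition 10.** For every $p>0$, the scales can be chosen so that, for all $k\le K$ and $w\in\mathbb R^d$, the event that $B(w,S_k)$ contains a $k$-bad particle is $p$-rare in $B(w,2D_k)$.

This statement involves neither activity nor density.

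*Proof.* We may assume that $p$ is small in terms of $d$ and $\varepsilon$. The required locality was just noted. There are no $0$-bad particles.

Assume the statement for some $k<K$, and write $D=D_k$, $R=R_k$ and $S=S_{k+1}$. Let $P$ be uniform in $B(w,100S)$. We show that the probability of a $(k+1)$-bad particle in $B(w,S)$ tends to $0$ as $S\to\infty$, uniformly in $P$ and $w$. Constants below do not depend on $S$.

**Step 1: bad particles of level $k$ are sparse.** Tile space by the closed cubes $Ri+[0,R]^d$, $i\in\mathbb Z^d$. Call a cube *spoiled* if there is a $k$-bad particle within distance $R$ of it.

Since $R/S_k=50\lambda$, this event is $C_1p$-rare in the $2R$-neighbourhood of the cube, where $C_1$ depends only on $d$ and $\varepsilon$. We take $p$ so small that Lemma 5 applies with $\Delta=6$.

Let $n=\lfloor S/(4\sqrt d\,R)\rfloor$. A *cube path* is a sequence of $n$ distinct cubes in which consecutive cubes touch and the first cube meets $B(w,4S)$. There are $O(S^d)3^{dn}$ cube paths. By Lemma 5, outside an event of probability $O(S^d)(3/10)^{dn}$,
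$$\text{every cube path contains at least }n/2\text{ unspoiled cubes.}\tag{4}$$

Cover $B(w,S)$ by $O(S^d)$ balls $B(o,1/3)$ with $o\in B(w,S)$. In Steps 2–4, assume that (4) holds and that one of these balls contains a $(k+1)$-bad particle $y$. Put $\Lambda=B(o,21S)$. Since $\operatorname{diam}\Lambda\le D_{k+1}$,
$$C_{k+1}(y)\text{ contains every particle joined to }y\text{ by a }c_{k+1}\text{-path in }\Lambda.\tag{5}$$

**Step 2: the set to be pushed.** Let $A$ be the component of $y$ in the graph of $k$-links on $V_k\cap B(o,20S)$. Since $y\in V_{k+1}$, we have $A\subset V_{k+1}$. We also have $\operatorname{diam}A\ge S$, because $A$ either is the whole $k$-component of $y$ or comes within $D$ of the boundary of $B(o,20S)$.

Let $Y=\bigcup_{a\in A}C_k(a)$. Let $X$ consist of $Y$ and all particles joined to $Y$ by an $\eta$-path contained in $B(o,20S)$. Then $X\subset\Lambda$, and any two particles of $X$ are joined by a $c_k$-path in $X$. By (5), $X\subset C_{k+1}(y)$.

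Every particle of $X$ is within $2D$ of $A$. To see this, consider an $\eta$-path in $B(o,20S)$ that starts in $Y$. If its grain has diameter less than $S_k$, the path stays within $D+S_k$ of $A$. Otherwise the path lies in $V_k$, by (F1). Its first particle is $k$-linked to $A$, so the whole path lies in $A$.

Finally, $y$ is not $(k+1)$-spreading, while $A\subset C_{k+1}(y)\cap V_{k+1}$. Hence there is $v\in B(y,2S)$ with $A\cap B(v,S)=\emptyset$.

**Step 3: there are many exposed places.** The compact set $F=\{\zeta:\operatorname{dist}(\zeta,A)=R\}$ separates $y$ from $v$. Divide the cubes that meet $F$ into classes connected by touching. This partitions $F$ into finitely many disjoint compact sets.

We use the Phragmén–Brouwer property of $\mathbb R^d$, $d\ge2$ [8, Ch. II]: if neither of two disjoint compact sets separates two given points, then neither does their union. It follows that one of the pieces of $F$, call it $Z$, separates $y$ from $v$.

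We claim that $\operatorname{diam}Z\ge S/2$. Let $\gamma$ be the union of the segments between $k$-linked particles of $A$. The sets $\gamma\ni y$ and $B(v,S/2)$ are connected, are disjoint from $F$, and have diameter at least $S$. If $\operatorname{diam}Z<S/2$, then $Z$ lies in a ball of diameter less than $S$. The complement of that ball is connected, since $d\ge2$, and it meets both sets. Then $Z$ would not separate $y$ from $v$.

The set $Z$ meets the segment $[y,v]$ at some point $\zeta_0$. By the claim, it contains a point at distance at least $S/4$ from $\zeta_0$. Join these two points by a sequence of distinct touching cubes that meet $Z$. The first $n$ of these cubes form a cube path inside $B(o,3S)$.

By (4), at least $n/2$ of them are unspoiled. In each such cube choose $\zeta\in F$, and choose $a\in A$ with $|a-\zeta|=R$. Then $a$ is not $k$-bad.

Nor is $a$ $k$-spreading. Otherwise, apply the definition to the point of $[a,\zeta]$ at distance $2S_k$ from $a$. This gives a particle of $C_k(a)\cap V_k$ within $R-S_k$ of $\zeta$. That particle belongs to $A$, contradicting $\zeta\in F$. We conclude that
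$$\Phi_k(a)\ge k.\tag{6}$$

**Step 4: each exposed place admits a useful push.** Put
$$m_e=\max_{x\in C_{k+1}(y)}\operatorname{lead}_{e,q_{k+1}}(x).$$
Since $y$ is $(k+1)$-bad, $\sum_em_e\le k$. For each $a$ from Step 3, we have $C_k(a)\subset C_{k+1}(y)$. So the term of $\Phi_k(a)$ indexed by $e$ is at most $m_e$. By (6), equality holds for every $e$:
$$\max_{x\in C_k(a)}\operatorname{lead}_{e,q_k}(x)=m_e\qquad(e\in\mathcal E).\tag{7}$$

By Step 2, the hypotheses of Lemma 9 hold for $X,a,\zeta$. Let $e$ be the direction chosen in that lemma, and let $x\in C_k(a)$ attain the maximum in (7). The lemma gives a displacement, supported in $B(x,r_k)$, after which $\operatorname{lead}_{e,q_{k+1}}(x)\ge m_e+1$. At least $n/(2|\mathcal E|)$ of our cubes give the same direction $e$. Fix this direction and put $m=m_e$.

We now use the setting of §3, with root $y$ and
$$b=c_k+t,\qquad \ell=d+1,\qquad r=q_{k+1}+K+\sqrt d,\qquad U=\{jtf:0\le j\le n_0,\ f\in\mathcal F\}.$$
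A particle is marked if its $\operatorname{lead}_{e,q_{k+1}}$ is at least $m+1$. Let $T$ be the graph on $X$ whose edges are the pairs with gap at most $c_k$.

By Lemma 9(a), each displacement is a push at a site of $\mathbb Z^d$ nearest to its particle $x$. By Lemma 9(b) and (c), these sites form a ready set. Each site is within a bounded distance of its cube, and the cubes are distinct and lie in $B(o,3S)$. So for large $S$ we can extract a separated ready set of $\lfloor\kappa S\rfloor$ sites, where $\kappa>0$ is a constant.

On the other hand, $b+2\ell t=c_{k+1}$. By (5) and the definition of $m_e$, no $(b+2\ell t)$-path in $\Lambda$ joins $y$ to a marked particle. Thus the event of Lemma 6 occurs.

**Step 5: summation.** For fixed $(o,e,m)$, Lemma 6 bounds the probability of this event by $O(S^{-d-1})$. There are $O(S^d)$ such triples. Therefore
$$P\big(B(w,S)\text{ contains a }(k+1)\text{-bad particle}\big)\le O(S^d)(3/10)^{dn}+O(S^{-1}).$$
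This is at most $p$ when $S=S_{k+1}$ is large enough. ∎

## 6. Proof of Theorem 3

Apply Proposition 10 with a small $p$, specified below. Write $S=S_K$, $D=D_K$ and $L=8m_*S$. Let $q\ge L$ be a multiple of $q_K$. Call a particle *loose* if its $\operatorname{lead}_{e,q}$ is at least $m_*$ for some $e\in\mathcal E$.

For $i\in\mathbb Z^d$, define two events.

- $E_i$: the ball $B(Si,L)$ contains a $K$-bad particle.
- $E_i'$: the ball $B(Si,L+D)$ contains a loose particle, or $B(Si,S)$ contains no particle.

Call $i$ *good* if neither event occurs. We will use only sites with $|i|_\infty\le\lceil n'/S\rceil+1$. For a suitable $C$, all the balls below then lie in $B(0,Cn')$.

**Both families of events satisfy the hypothesis of Lemma 5.** The ratios $L/S$ and $D/S$ depend only on $d$ and $\varepsilon$. So $E_i$ is $C_2p$-rare in $B(Si,L+2D)$, and these balls are disjoint for sites at distance at least $\Delta$, where $C_2$ and $\Delta$ depend only on $d$ and $\varepsilon$. Choose $p\le p_\Delta/C_2$. This fixes all the scales.

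Next put $B_i=B(Si,L+D+q+K)$. Fix a finite set $G\subset B(0,L+D+K)$ such that every point of this ball is within $\beta$ of $G$. On $E_i'$ we can create an empty ball of radius $1+\beta$ centred at a point of $Si+G$, by moving particles within $B_i$ by vectors in $U'=q^{-1}\mathbb Z^d\cap B(0,K)$. If there is a loose particle, this follows from Lemma 7. If $B(Si,S)$ is empty, no move is needed.

Suppose the balls $B_i$, $i\in J$, are at mutual distance at least 3. Then these moves can be made simultaneously. Let $h$ bound the number of particles in one such ball. Lemma 4, applied to $\bigcup_{i\in J}B_i$, and the hypothesis on holes give
$$P\Big(\bigcap_{i\in J}E_i'\Big)\le\big(|U'|^h\,|G|\,\delta\big)^{|J|}.$$
So Lemma 5 also applies to $(E_i')$, once $\delta$ is small enough.

If no site of a finite set $I$ is good, then one of the two types of event occurs on at least half of $I$. Hence
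$$P(\text{no site of }I\text{ is good})\le2\cdot100^{-|I|}.\tag{8}$$

**Paths of good sites give $\varepsilon$-paths.** Let $i$ be good, and let $a\in V_K\cap B(Si,L)$. No particle of $C_K(a)$ is loose, so $\Phi_K(a)<m_*|\mathcal E|=K$. Since $a$ is not $K$-bad, it is $K$-spreading.

The ball $B(Si,S)$ contains a particle, and that particle is not loose. By Lemma 8, a grain of diameter at least $S$ meets $B(Si,L)$. By (F1), $V_K$ meets $B(Si,L)$. A particle of $V_K$ closest to $Si$ is therefore $K$-spreading. It must lie in $B(Si,S)$, since otherwise spreading would give a closer one. Thus $V_K\cap B(Si,S)\ne\emptyset$.

If $i'$ is a nearest neighbour of $i$, spreading shows that every particle of $V_K\cap B(Si,S)$ is $K$-linked to a particle of $V_K\cap B(Si',S)$. Recall that $c_K\le\varepsilon$. So a nearest-neighbour path of good sites from $i$ to $j$ yields an $\varepsilon$-path from $B(Si,S)$ to $B(Sj,S)$.

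**The Peierls estimate.** Put $n_1=\lfloor n/(2\sqrt d\,S)\rfloor$ and $n_2=\lceil n'/S\rceil+1$. Consider the $(2n_1+1)^{d-2}$ disjoint planar annuli
$$\{j\in\mathbb Z^2:n_1\le|j|_\infty\le n_2\}\times\{j'\},\qquad j'\in\{-n_1,\dots,n_1\}^{d-2}.$$

Suppose no $\varepsilon$-path joins $B(0,n)$ to $\{|x|\ge n'\}$. Then none of these annuli is crossed by a nearest-neighbour path of good sites. By planar duality, each annulus contains a circuit of non-good sites around its centre, with diagonal steps allowed.

Such a circuit has $\ell\ge n_1$ sites, and there are at most $(2\ell+1)^28^\ell$ circuits with $\ell$ sites. Apply (8) to the union of one circuit from each annulus, and sum over the choices. The probability that there is no such $\varepsilon$-path is at most
$$2\Big(\sum_{\ell\ge n_1}(2\ell+1)^2(8/100)^\ell\Big)^{(2n_1+1)^{d-2}}\le2\cdot2^{-n_1^{d-1}}$$
once $n_1$ is large. This proves Theorem 3, and hence Theorems 1 and 2. ∎
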